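\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\BP}{\mathbb P}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CH}{\mathcal H}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bC}{\mathbf C}
\newcommand{\bL}{\mathbf L}
\newcommand{\bt}{\mathbf t}
\newcommand{\sG}{\mathsf G}
\newcommand{\tA}{\widetilde A}
\newcommand{\tB}{\widetilde B}

\begin{document}

\title{Plane Curve Singularities and the Macdonald Integrable System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Negut \cite{N} proved that the generating function $Z(m)$ of the equivariant Chern polynomials of Laumon spaces is, up to a monomial, a quotient: an eigenfunction of the Calogero--Sutherland hamiltonian, divided by the $(m+1)$-st power of the Weyl denominator. In $K$-theory one obtains the Macdonald function of type $A$ \cite{BFS}. These results describe one eigenfunction at a time. But eigenfunctions can also be multiplied, and transformed by the modular group. Iterating these two operations produces the refined invariants of algebraic knots \cite{CD}. We will show that all of this structure, for every reduced root system, comes from one measure on the space of plane curve singularities.

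Let $\CO$ be a two-dimensional complete regular local ring whose residue field has $p$ elements, for example $\BF_p[[x,y]]$. Here $p$ is any prime power. Fix a root system with simple roots $\alpha_i$ and a transcendental number $q$ of modulus $1$, and put
$$q_i=q^{(\alpha_i,\alpha_i)/2},\qquad t_i=pq_i.$$
We integrate over tuples $\bC=(C_i)$ of reduced curves in $\operatorname{Spec}\CO$ without common components, one curve for each simple root. The measure is Haar measure on their equations, multiplied by
\begin{equation}\label{weight}
\omega(\bC)=\prod_i\left((pq_i^2)^{\delta(C_i)}\prod_{b\subset C_i}\frac{1-t_i^{-d_b}}{1-q_i^{d_b}}\right)\prod_{i<j}q^{(\alpha_i,\alpha_j)\,C_i\cdot C_j}.
\end{equation}
In this formula $\delta$ is the delta invariant, $b$ runs over the branches of $C_i$, and $d_b$ is the residue degree of the normalization of $b$. For a curve $L$ write $\bC\cdot L=\sum_i(C_i\cdot L)\alpha_i$. Let $\bt$ be the point of the torus with $\bt^{\alpha_i}=t_i$. Given smooth transversal curves $A$ and $B$, set
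\begin{align*}
Z_A(X)&=\int\omega(\bC)\,(\bt X)^{\bC\cdot A}\,d\bC,\\
Z_{A,B}(X,S)&=\int\omega(\bC)\,(\bt X)^{\bC\cdot A}(\bt S)^{\bC\cdot B}\,d\bC.
\end{align*}
Our first result (Theorem \ref{node}) is that
\begin{equation}\label{first}
Z_A(X)=\prod_{\alpha>0}\frac{(q_\alpha t_\alpha^{-1}X^\alpha;q_\alpha)_\infty}{(q_\alpha X^\alpha;q_\alpha)_\infty},
\qquad \frac{Z_{A,B}(X,S)}{Z_A(X)}=P(X|S),
\end{equation}
where $P(X|S)$ is the Macdonald function with spectral parameter $S$. The coefficients are rational functions of $p$ and $q$. If one puts $p=q^m$ and lets $q\to1$, then $Z_A$ becomes $\prod(1-X^\alpha)^{m+1}$. Thus the numerator and the denominator in the formula for $Z(m)$ belong to a node and to a smooth curve, respectively. Bispectral duality is the exchange of the two branches of the node.

The node can be replaced by any singularity. Let $\bL=\sum_j\lambda_jL_j$ be a curve whose branches $L_j\neq A$ are colored by dominant weights $\lambda_j$, and put
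\begin{equation}\label{def P}
\CP_A(\bL)=\frac{X^{-\bL\cdot A}}{Z_A(X)}\int\omega(\bC)\,(\bt X)^{\bC\cdot A}\,q^{-\langle\bC,\bL\rangle}\,d\bC,
\end{equation}
where $\bL\cdot A=\sum_j(L_j\cdot A)\lambda_j$ and $\langle\bC,\bL\rangle=\sum_j(\lambda_j,\bC\cdot L_j)$. Our main result (Theorem \ref{links}) is that \emph{this series is a Weyl-invariant Laurent polynomial, computed by the double affine Hecke algebra from the resolution of $\bL$.} For a single branch, its principal specialization is the DAHA--Jones polynomial of Cherednik and Danilenko (Corollary \ref{knots}). So the refined invariants of algebraic knots, in all types and colors, are averages of the abelian quantity $q^{-\langle\bC,\bL\rangle}$.

Finally, $\CO$ may have mixed characteristic, and then \eqref{weight} is the Dotsenko--Fateev integrand over a non-archimedean field. Over $\BC$, the three-point integral of Toda theory has been evaluated in special cases \cite{FL}. In Theorem \ref{three point} we compute its non-archimedean counterpart for all weights and all numbers of integration variables. The values at dominant weights are the Littlewood--Richardson coefficients of Macdonald polynomials.

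Let us compare this with earlier work. Geometric formulas for invariants of algebraic links have been proved or conjectured in terms of Hilbert schemes, compactified Jacobians and orbital integrals \cite{ORS,Mau,GN,CP,KT}. These concern type $A$. We know of no earlier geometric formula that covers the refined invariants in every type and color. The idea of integrating over the equations of curves is due to Campillo, Delgado and Gusein-Zade \cite{CDG}, who obtained the Alexander polynomial in this way. Gorsky \cite{G} used blow-ups to derive functional equations for motivic integrals of a related kind. In rank one, our weight on polynomials is that of Fu and Zhu \cite{FZ}, and Theorem \ref{three point} is the unramified case of their Selberg integral.

There are two limits to what we prove. The parameters satisfy $t_\alpha=pq_\alpha$. Such parameters are Zariski dense in the simply laced case, but they impose one relation when there are two root lengths. Moreover, our integrals oscillate, and we deduce no positivity statements from them.

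The paper is organized as follows. Section \ref{basic} collects the facts that we quote from Macdonald and Cherednik. In Section \ref{macdonald} we derive a quadratic identity for the Macdonald function. In Section \ref{curves} we describe how the measure changes under a blow-up. In Section \ref{generating} we see that blowing up a node gives the same quadratic identity, and deduce \eqref{first}. Section \ref{operators} treats arbitrary singularities, and Section \ref{toda} treats the three-point integral.

\section{Basic Definitions}\label{basic}

\subsection{}
Fix a reduced irreducible root system whose short roots have square length $2$. Let $W$ be its Weyl group, $\Lambda$ its weight lattice and $Q^+$ the monoid spanned by the simple roots. Let $\rho$ and $\rho^\vee$ be the half-sums of the positive roots and coroots, and let $|\gamma|$ be the height of $\gamma\in Q^+$.

In this section and the next, $q$ is any transcendental number, with a fixed logarithm. Let $T=\operatorname{Hom}(\Lambda,\BC^*)$, and write $X^\lambda$ for the value of $X\in T$ on $\lambda$. We will use the points $q^\nu$, $\bt$ and $S_\mu$ of $T$ given by
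$$(q^\nu)^\lambda=q^{(\nu,\lambda)},\qquad \bt^\lambda=q^{(\lambda,\rho)}p^{\langle\lambda,\rho^\vee\rangle},\qquad S_\mu=q^{-\mu}\bt^{-1}.$$
A \emph{power series} in $X$ is a formal series in the variables $X^{\alpha_i}$, and $X=0$ means that all of these vanish. We write $[X^\gamma]$ for the coefficient of $X^\gamma$, and $T_\nu f(X)=f(q^\nu X)$.

\subsection{}
Put $q_\alpha=q^{(\alpha,\alpha)/2}$ and $t_\alpha=pq_\alpha$. Define the power series
\begin{align*}
\Xi(X)&=\exp\sum_{\alpha>0,\,n\geq1}\frac{q_\alpha^n-p^{-n}}{n(1-q_\alpha^n)}X^{n\alpha},\\
\Delta_+(X)&=\exp\sum_{\alpha>0,\,n\geq1}\frac{t_\alpha^n-1}{n(1-q_\alpha^n)}X^{n\alpha}.
\end{align*}
The first is the meaning of the product in \eqref{first}. The second is the expansion of $\prod_{\alpha>0}(X^\alpha;q_\alpha)_\infty/(t_\alpha X^\alpha;q_\alpha)_\infty$.

Let $\Xi^{[d]}$ be obtained from $\Xi$ by replacing $(p,q,X)$ with $(p^d,q^d,X^d)$. Since the affine line has $p^n$ points over $\BF_{p^n}$, taking logarithms gives
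\begin{equation}\label{euler}
\prod_{y\in\BA^1}\Xi^{[d_y]}=\Delta_+,
\end{equation}
where $y$ runs over the closed points and $d_y$ is the degree of $y$.

\subsection{}
For dominant $\mu$, let $P_\mu\in\BC[T]^W$ be the Macdonald polynomial with lowest term $X^{-\mu}$. (Our $X^\lambda$ is the $e^{-\lambda}$ of \cite{N}.) For small $q>0$, these polynomials are orthogonal for
$$\langle f,g\rangle=\int f(X)g(X^{-1})\Delta(X),\qquad \Delta(X)=\Delta_+(X)\Delta_+(X^{-1}),$$
where the integral is over the compact torus.

Let $\chi(S)=\sum_{w\in W}S^{w\rho}$, so that $\chi(S^{-1})=\chi(S)$. The Macdonald operator attached to $\chi$ has the form
$$D=\sum_{-\rho\leq\nu\leq\rho}A_\nu(X)T_\nu,$$
where the $A_\nu$ are rational functions of the $X^{\alpha_i}$, regular at $X=0$. We will use its eigenvalues, its extreme coefficient and its formal self-adjointness (see \cite{M,LS}):
\begin{gather}
DP_\mu=\chi(S_\mu)P_\mu,\qquad \sum_\nu A_\nu(0)(\bt S)^\nu=\chi(S),\label{eigenvalue}\\
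A_{-\rho}(X)=\bt^\rho\,\Xi(q^{-\rho}X)/\Xi(X),\label{extreme}\\
\Delta(X)A_\nu(X)=\Delta(q^\nu X)A_{-\nu}(q^\nu X).\label{adjoint}
\end{gather}

\subsection{}
Let $\nabla$ be the operator on $\BC[T]^W$ given by
$$\nabla P_\mu=\nabla_\mu P_\mu,\qquad \nabla_\mu=q^{(\mu,\mu)/2}\,\bt^\mu.$$
Let $\sG$ be the following automorphism of the algebra of difference operators. It is conjugation by a Gaussian.
$$\sG\Big(\sum_\eta h_\eta(X)T_\eta\Big)=\sum_\eta h_\eta(X)\,q^{(\eta,\eta)/2}X^\eta\,T_\eta.$$
We need two theorems of Cherednik.

\begin{theorem}[\cite{C1}]\label{mehta}
Let $q>0$ be small and let $\theta=\sum_{\nu\in\Lambda}q^{(\nu,\nu)/2}X^\nu$. There are constants $\kappa_\lambda$ such that, for all dominant $\lambda$ and $\mu$,
$$\frac{\langle\theta P_\mu,P_\lambda\rangle}{\langle P_\lambda,P_\lambda\rangle}=\kappa_\lambda\,\nabla_\mu\,P_\mu(q^\lambda\bt).$$
\end{theorem}

Let $\CH$ be the image of the spherical double affine Hecke algebra in the endomorphisms of $\BC[T]^W$. It contains the multiplication operators. Its elements are finite sums $\sum_{\eta\in\Lambda}h_\eta T_\eta$, where the denominators of the rational functions $h_\eta$ are products of factors $1-q_\alpha^jX^\alpha$.

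\begin{theorem}[\cite{C2}]\label{modular}
The algebra $\CH$ is preserved by $\sG$ and by conjugation by $\nabla$.
\end{theorem}

These two automorphisms are the inverses of the generators $\tau_+$ and $\tau_-$ of Cherednik's projective action of the modular group.

\section{The Macdonald Function}\label{macdonald}

\subsection{}
We begin by noting that
\begin{equation}\label{distinct}
\chi(q^{\nu+\gamma}\bt)\neq\chi(q^\nu\bt)\qquad\text{for all }\nu\in\Lambda,\ \gamma\in Q^+\setminus0.
\end{equation}
Indeed, the difference is a Laurent polynomial in a root of $q$, with algebraic coefficients. Its derivative at $q=1$ is $(\gamma,v)$, where $v=\sum_wp^{\langle w\rho,\rho^\vee\rangle}w\rho$. Pairing $w$ with $s_iw$ shows that $(\alpha_i,v)>0$ for every $i$. So the polynomial is nonzero, and $q$ is transcendental.

The \emph{Macdonald function} is the power series $P(X|S)=\sum_{\gamma\in Q^+}c_\gamma(S)X^\gamma$ with $c_0=1$ and
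\begin{equation}\label{difference}
\sum_\nu A_\nu(X)(\bt S)^\nu P(q^\nu X|S)=\chi(S)P(X|S).
\end{equation}
We put $\Phi(X,S)=\Xi(X)P(X|S)$.

\begin{proposition}\label{series}
Equation \eqref{difference} has a unique solution. Each $c_\gamma$ is a rational function of the $S^{\alpha_i}$, regular at $S=0$ and at all points $q^\nu\bt^{\pm1}$. We have
$$\Phi(X,0)=1,\qquad P(X|S_\mu)=X^\mu P_\mu(X)\quad\text{for dominant }\mu.$$
If $0<q<1$, then $|c_\gamma(S)|\leq M^{|\gamma|}$ on a polydisc around $S=0$, for some $M$.
\end{proposition}

\begin{proof}
Write $A_\nu=\sum_\beta A_{\nu,\beta}X^\beta$. By \eqref{eigenvalue}, equation \eqref{difference} reads
$$\big(\chi(S)-\chi(q^\gamma S)\big)c_\gamma=\sum_{\beta>0}\sum_\nu A_{\nu,\beta}\,(q^{\gamma-\beta}\bt S)^\nu c_{\gamma-\beta}.$$
Multiply by $(q^\gamma S)^\rho$. All coefficients become polynomials in the $S^{\alpha_i}$, and the one on the left has constant term $q^{(\gamma,\rho)}-1$. Together with \eqref{distinct}, this gives uniqueness and regularity.

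At $S=S_\mu$, the equation is solved by $X^\mu P_\mu$. If we multiply \eqref{difference} by $S^\rho$ and set $S=0$, only the term $\nu=-\rho$ remains. By \eqref{extreme}, it says that $\Phi(X,0)$ is invariant under $T_{-\rho}$, and hence equals $1$.

Now let $0<q<1$ and let $S$ be small. The coefficient on the left is bounded away from zero, uniformly in $\gamma\neq0$. The coefficient of $c_{\gamma-\beta}$ on the right is bounded by an exponential in $|\beta|$. The estimate follows by induction.
\end{proof}

\subsection{}
The same series extracts coefficients in the basis of Macdonald polynomials.

\begin{lemma}\label{dual}
For $f\in\BC[T]^W$ and dominant $\lambda$, the coefficient of $P_\lambda$ in $f$ is
$$[X^{-\lambda}]\;f(X)\,\Delta_+(X)\,\Phi(X,q^\lambda\bt).$$
\end{lemma}

\begin{proof}
The quotient $\Delta/(\Delta_+\Xi)$ is a product of ratios of theta functions, and $T_\nu$ multiplies it by $\bt^{-2\nu}$. So \eqref{adjoint} gives the identity of power series
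$$T_\nu(\Delta_+\Xi A_{-\nu})=\bt^{2\nu}\Delta_+\Xi A_\nu.$$
Put $g=X^\lambda\Delta_+\Phi(X,q^\lambda\bt)$. By this identity and \eqref{difference},
$$\sum_\nu T_\nu(A_{-\nu}g)=\chi(q^\lambda\bt)\,g.$$
The operator on the left is the transpose of $D$ for the constant term pairing. Hence
$$\big(\chi(q^\mu\bt)-\chi(q^\lambda\bt)\big)\,[X^0](P_\mu g)=0.$$
The constant term is $1$ if $\mu=\lambda$, and is $0$ unless $\mu-\lambda\in Q^+$. In the remaining cases it vanishes by \eqref{distinct}.
\end{proof}

\subsection{}
The next identity is a formal version of Theorem \ref{mehta}. Versions of it in type $A$ go back to \cite{EV}. The symmetry that it implies is known \cite{NS,St}.

\begin{proposition}\label{quadratic}
We have
\begin{equation}\label{identity}
\Phi(X,S)=\sum_{m\in Q^+}q^{(m,m)/2}(XS)^m\,[U^m]\;\Phi(U,X)\,\Phi(U,S)\,\frac{\Delta_+(U)}{\Xi(U)}
\end{equation}
as power series in $X$ with coefficients rational in $S$. In particular, $\Phi(X,S)=\Phi(S,X)$ as power series in $X$ and $S$.
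\end{proposition}

\begin{proof}
The coefficients are rational in a root of $q$, so we may assume that $q>0$ is small. Call the right hand side $\Psi(X,S)$. Fix a dominant weight $\mu$. Then
$$\Psi(X,S_\mu)=\sum_mq^{(m,m)/2}(XS_\mu)^m\,[U^m]\;\Phi(U,X)\,\Delta_+(U)\,U^\mu P_\mu(U).$$
By the estimate in Proposition \ref{series}, this converges to a holomorphic function near $X=0$.

Let $X=q^\lambda\bt$, with $\lambda$ so deep in the dominant chamber that $X$ lies in this neighborhood. Apply Lemma \ref{dual} to the product of $P_\mu$ with each orbit sum in $\theta$, and add. The term $\nu=\mu-\lambda-m$ of $\theta$ produces the term $m$ above, and we find
$$\frac{\langle\theta P_\mu,P_\lambda\rangle}{\langle P_\lambda,P_\lambda\rangle}=q^{(\lambda-\mu,\lambda-\mu)/2}\,\Psi(q^\lambda\bt,S_\mu).$$
By Theorem \ref{mehta}, the left hand side is $\kappa_\lambda\,q^{(\mu,\mu)/2-(\lambda,\mu)}P(q^\lambda\bt|S_\mu)$. Comparing with the case $\mu=0$, we get
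\begin{equation}\label{proportional}
\Psi(X,S)=\Psi(X,S_0)\,P(X|S)
\end{equation}
for $X=q^\lambda\bt$ and $S=S_\mu$.

The points $q^\lambda\bt$ contain a product of sequences tending to $0$, so \eqref{proportional} holds as a power series in $X$. The points $S_\mu$ are Zariski dense, so it holds for all $S$. At $S=0$ it reads $1=\Psi(X,S_0)/\Xi(X)$. Therefore $\Psi=\Phi$.
\end{proof}

Dividing \eqref{identity} by $\Xi(X)$ and using the symmetry, we obtain the form
\begin{equation}\label{identity 2}
P(X|S)=\sum_{m\in Q^+}q^{(m,m)/2}(XS)^m\,[U^m]\;P(X|U)\,\Delta_+(U)\,P(U|S).
\end{equation}

\section{Spaces of Curves}\label{curves}

\subsection{}
From now on $|q|=1$. Let $\CO$ be as in the introduction, with maximal ideal $\fm$. A \emph{curve} is an element of $(\CO\setminus0)/\CO^\times$; the empty curve is allowed. It is \emph{smooth} if its equation lies in $\fm\setminus\fm^2$. The intersection number of the curves with equations $g,g'$ is the length of $\CO/(g,g')$. For a reduced curve, $\delta$ is the length of the quotient of the normalization of $\CO/g$ by $\CO/g$.

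The measure $dC$ is the image of additive Haar measure on $\CO$, normalized so that $\CO^\times$ has volume $1$. The curves containing a given nonempty curve form a null set, which we ignore.

Let $A$ be a smooth curve with equation $e$, and let $C$ be a curve not containing it, with equation $g$. Multiplication by $g$ is injective on the compact ring $\CO/e^N$, with cokernel of size $p^{N(C\cdot A)}$. Hence
\begin{equation}\label{ball}
\operatorname{vol}(g\CO^\times+e^N\CO)=p^{-N(C\cdot A)}\qquad(N\geq1).
\end{equation}

\subsection{}
Blow up the closed point, and let $E\cong\BP^1_{\BF_p}$ be the exceptional curve. The completed local ring $\CO_y$ at a closed point $y\in E$ is a ring of the same kind, with $p^{d_y}$ elements in its residue field. \emph{All constructions over $\CO_y$ will be made with the parameters $(p^{d_y},q^{d_y})$.}

Since $\CO$ is complete, strict transform is a bijection between curves $C$ and families $(C_y)_{y\in E}$ of curves not containing $E$, almost all of them empty. If $C$ and $C'$ have multiplicities $m$ and $m'$, the classical formulas for a blow-up are
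\begin{equation}\label{noether}
\begin{gathered}
m=\sum_yd_y\,C_y\cdot E,\qquad C\cdot C'=mm'+\sum_yd_y\,C_y\cdot C'_y,\\
\delta(C)=\binom m2+\sum_yd_y\,\delta(C_y).
\end{gathered}
\end{equation}

\begin{lemma}\label{jacobian}
On curves of multiplicity $m$, we have $dC=p^{-m(m+1)/2}\prod_ydC_y$.
\end{lemma}

\begin{proof}
The global functions on the thickened curve $NE$ are $\CO/\fm^N$. So two curves $g,g'$ of multiplicity $m$ have strict transforms that agree on $NE$ if and only if $g'\in g\CO^\times+\fm^{m+N}$. The volume of this set is
$$\frac{|(\CO/\fm^N)^\times|}{|(\CO/\fm^{m+N})^\times|}=p^{-mN-m(m+1)/2}.$$
By \eqref{ball}, its volume for $\prod_ydC_y$ is $p^{-mN}$. As $N$ grows, these sets form finer and finer partitions which separate curves. They therefore determine both measures.
\end{proof}

The multiplicity of a tuple $\bC$ is $m=\sum m_i\alpha_i$, where $m_i$ is the multiplicity of $C_i$. Combining Lemma \ref{jacobian} with \eqref{noether} gives the formula on which the paper rests.

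\begin{proposition}\label{blowup}
On tuples of multiplicity $m\in Q^+$,
$$\omega(\bC)\,d\bC=q^{(m,m)/2}\,\bt^{-m}\prod_y\omega(\bC_y)\,d\bC_y.$$
\end{proposition}

\begin{proof}
The factors of \eqref{weight} attached to branches are the same on both sides, by our convention on $\CO_y$. What remains is
$$\prod_ip^{-m_i(m_i+1)/2}(pq_i^2)^{m_i(m_i-1)/2}\prod_{i<j}q^{(\alpha_i,\alpha_j)m_im_j}=q^{(m,m)/2}\prod_i(pq_i)^{-m_i}.\qedhere$$
\end{proof}

\subsection{}
For a smooth curve $A$, we write $\tA$ for its strict transform and $a$ for the point $\tA\cap E$.

\begin{lemma}\label{convergence}
For $\gamma\in Q^+$, the integral of $|\omega(\bC)|$ over $\{\bC\cdot A=\gamma\}$ is finite. It is bounded by a constant depending only on $\gamma$, $p$ and $q$.
\end{lemma}

\begin{proof}
The sum of the $d_b$ over the branches of $C_i$ is at most $C_i\cdot A$. So $|\omega(\bC)|$ is at most a constant times $\prod_ip^{\delta(C_i)}$. It is therefore enough to bound
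$$M_n(p,N)=\sup_{\CO,A}\int_{C\cdot A=n,\ \delta(C)\leq N}p^{\delta(C)}\,dC$$
independently of $N$. This supremum is finite for each $N$. We use induction on $n$, for all $p$ at once. For $n\leq1$ we have $\delta=0$.

Let $n\geq2$, and blow up. On curves of multiplicity $m\leq n$,
$$p^{\delta(C)}dC=p^{-m}\prod_yp^{d_y\delta(C_y)}dC_y.$$
There are finitely many possibilities for the divisor $\sum_y(C_y\cdot E)\,y$ on $E$. Those with all coefficients less than $n$ contribute at most a constant $K$, by induction. The others are the divisors $ny$ with $y$ rational. For them $m=n$, which forces $y\neq a$. Hence
$$M_n(p,N)\leq K+p^{1-n}M_n(p,N),$$
and $p^{1-n}<1$.
\end{proof}

Thus $Z_A$, $Z_{A,B}$ and $\CP_A(\bL)$ are well-defined series in $X$. Each coefficient of $Z_{A,B}$ is a power series in $S$ which converges absolutely when all $|(\bt S)^{\alpha_i}|\leq1$.

\section{The Generating Function of a Node}\label{generating}

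\subsection{}
We can now prove \eqref{first}.

\begin{theorem}\label{node}
For every $\CO$ and all smooth transversal curves $A$ and $B$,
$$Z_A(X)=\Xi(X),\qquad Z_{A,B}(X,S)=\Phi(X,S).$$
Consequently, $\CP_A(\mu B)=P_\mu$ for every dominant weight $\mu$.
\end{theorem}

\begin{proof}
Blow up, and let $b=\tB\cap E$. Write $Z_y$ for the series $Z_E$ over $\CO_y$. We record the multiplicity $m=\sum d_y\,\bC_y\cdot E$ by the monomial $(\bt U)^m$. Proposition \ref{blowup} and \eqref{noether} give
\begin{align}
Z_{A,B}(X,S)&=\sum_mq^{(m,m)/2}(XS)^m[U^m]\,Z_{E,\tA}(U,X)\,Z_{E,\tB}(U,S)\prod_{y\neq a,b}Z_y(U^{d_y}),\label{rec 2}\\
Z_A(X)&=\sum_mq^{(m,m)/2}(X/\bt)^m[U^m]\,Z_{E,\tA}(U,X)\prod_{y\neq a}Z_y(U^{d_y}).\label{rec 1}
\end{align}
The series $\Phi$ and $\Xi$ satisfy the same equations. Indeed, by \eqref{euler} the first equation becomes \eqref{identity}. The second becomes its specialization at $S=S_0=\bt^{-1}$, where $\Phi(X,S_0)=\Xi(X)$.

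We prove both formulas by induction on the total degree $n$, for all $\CO$ and $q$ at once. They hold in degree $0$. In \eqref{rec 2}, the term $m=0$ equals $1$. In the other terms, the part of degree $n$ involves only parts of degree less than $n$ of the factors. So $Z_{A,B}=\Phi$ in degree $n$.

It remains to treat $Z_A$ in degree $n$. For $n=1$, the curves with $C\cdot A=1$ are smooth and have volume $p^{-1}$. Thus
$$[X^{\alpha_i}]Z_A=\frac{t_i}p\cdot\frac{1-t_i^{-1}}{1-q_i}=\frac{q_i-p^{-1}}{1-q_i}=[X^{\alpha_i}]\,\Xi.$$
For $|\gamma|=n\geq2$, let $\varepsilon(\CO,A)=[X^\gamma](Z_A-\Xi)$. In \eqref{rec 1}, the only terms not yet known are those where all of $U^\gamma$ comes from one rational point $y\neq a$. So
$$\varepsilon(\CO,A)=q^{(\gamma,\gamma)/2}\,\bt^{-\gamma}\sum_{y\in E(\BF_p)\setminus a}\varepsilon(\CO_y,E).$$
Let $M$ be the supremum of $|\varepsilon|$ over all pairs $(\CO,A)$ with residue field $\BF_p$. It is finite by Lemma \ref{convergence}. Since $|\bt^{-\gamma}|=p^{-n}$, we have $M\leq p^{1-n}M$, and so $M=0$.

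The last statement follows by setting $\bt S=q^{-\mu}$, which lies in the domain of absolute convergence, and applying Proposition \ref{series}.
\end{proof}

\section{The Operators $H(\bL)$}\label{operators}

\subsection{}
Let $A,B$ be smooth and transversal, and let $\bL$ be a colored curve containing neither of them. We say that $H\in\CH$ \emph{represents} $\bL$ at $(A,B)$ if
\begin{equation}\label{represents}
HP_\mu=q^{(\mu,\bL\cdot B)}\,\CP_A(\bL+\mu B)\qquad\text{for all dominant }\mu.
\end{equation}
There is at most one such operator, and we denote it by $H_{A,B}(\bL)$. Note that $\CP_A(\bL)=H_{A,B}(\bL)\cdot1$, and that $H_{A,B}(0)=1$ by Theorem \ref{node}.

After a blow-up, let $\bL_y$ be the strict transform of $\bL$ at $y$. Let $\ell=\sum_yd_y\,\bL_y\cdot E\in\Lambda$ be the multiplicity of $\bL$, and put
$$\ell_a=\bL_a\cdot E,\qquad \kappa=\bt^{\ell_a}\nabla_\ell^{-1},\qquad f_y(X)=\CP_E(\bL_y)(X^{d_y}).$$

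\begin{theorem}\label{links}
If $\bL$ does not contain $A$, then $\CP_A(\bL)\in\BC[T]^W$, and
\begin{equation}\label{rule 1}
\CP_A(\bL)=\kappa\cdot\sG\big(H_{\tA,E}(\bL_a)\big)\,\nabla\Big(\prod_{y\neq a}f_y\Big).
\end{equation}
If $\bL$ contains neither $A$ nor $B$, then $H_{A,B}(\bL)\in\CH$ exists, and
\begin{equation}\label{rule 2}
H_{A,B}(\bL)=\kappa\cdot\sG\big(H_{\tA,E}(\bL_a)\big)\circ\nabla\circ\prod_{y\neq a,b}f_y\circ H_{E,\tB}(\bL_b)\circ\nabla^{-1}.
\end{equation}
Together with $\CP_A(\mu B)=P_\mu$ and $H_{A,B}(0)=1$, these rules compute $\CP_A(\bL)$ in finitely many steps.
\end{theorem}

\begin{proof}
We first prove \eqref{rule 1} under two assumptions: the operator $H_{\tA,E}(\bL_a)=\sum h_\eta T_\eta$ exists, and $g=\prod_{y\neq a}f_y$ lies in $\BC[T]^W$. Consider the following integral over $\CO_a$:
$$J(X,U)=\frac{X^{-\bL_a\cdot\tA}}{\Xi(X)}\int\omega(\bC)\,(\bt X)^{\bC\cdot\tA}(\bt U)^{\bC\cdot E}\,q^{-\langle\bC,\bL_a\rangle}\,d\bC.$$
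By \eqref{def P} and \eqref{euler}, the integrals over the points $y\neq a$ have product $\Delta_+(U)U^{\ell-\ell_a}g(U)$. So Proposition \ref{blowup} and \eqref{noether} give
\begin{equation}\label{blown up}
\CP_A(\bL)=X^{-\ell}\sum_mq^{(m,m)/2-(m,\ell)}(X/\bt)^m\,[U^m]\;J(X,U)\,\Delta_+(U)\,U^{\ell-\ell_a}g(U).
\end{equation}
We may let $m$ run over all of $\Lambda$, because the added terms vanish.

We claim that
\begin{equation}\label{kernel}
J(X,U)=\sum_\eta h_\eta(X)\,(\bt U)^{\eta+\ell_a}\,P(q^\eta X|U),
\end{equation}
where the $h_\eta$ are expanded at $X=0$. For dominant $\nu$, the definitions give
$$J(X,S_\nu)=X^\nu\,\CP_{\tA}(\bL_a+\nu E)=q^{-(\nu,\ell_a)}X^\nu\sum_\eta h_\eta T_\eta P_\nu.$$
This is \eqref{kernel} at $\bt U=q^{-\nu}$. These points are dense in the compact torus, because $q$ is not a root of unity. By Lemma \ref{convergence} and Theorem \ref{node}, the coefficient of any power of $X$ on either side is an absolutely convergent Fourier series in $\bt U$. The claim follows.

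Substitute \eqref{kernel} into \eqref{blown up}, and expand $g$ in Macdonald polynomials. Consider the contribution of one $\eta$ and one polynomial $P_\nu=U^{-\nu}P(U|S_\nu)$. Put $m=m'+\eta+\ell-\nu$. The exponent of $q$ in \eqref{blown up} becomes
$$\tfrac12(m'+\eta-\nu,m'+\eta-\nu)-\tfrac12(\ell,\ell).$$
Writing $Y=q^\eta X$, we find that the contribution is the product of
$$\kappa\,\nabla_\nu\,h_\eta(X)\,q^{(\eta,\eta)/2}X^\eta$$
and
$$Y^{-\nu}\sum_{m'}q^{(m',m')/2}(YS_\nu)^{m'}[U^{m'}]\;P(Y|U)\,\Delta_+(U)\,P(U|S_\nu).$$
By \eqref{identity 2}, the second factor is $P_\nu(Y)=T_\eta P_\nu$. Summing over $\eta$ and $\nu$ gives \eqref{rule 1}.

Next assume that $H_{\tA,E}(\bL_a)$ and $H_{E,\tB}(\bL_b)$ exist, and that $f_y\in\BC[T]^W$ for $y\neq a,b$. Apply \eqref{rule 1} to $\bL+\mu B$. Its multiplicity is $\ell+\mu$, and its factor at $b$ is
$$q^{-(\mu,\bL_b\cdot\tB)}H_{E,\tB}(\bL_b)P_\mu.$$
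We have $\nabla_{\ell+\mu}=q^{(\ell,\mu)}\nabla_\ell\nabla_\mu$ and $\bL\cdot B=\ell+\bL_b\cdot\tB$. It follows that the right hand side of \eqref{rule 2} satisfies \eqref{represents}. It lies in $\CH$ by Theorem \ref{modular}.

Finally, we remove the assumptions. We prove that $\CP_A(\bL)\in\BC[T]^W$ and that $H_{A,B}(\bL)$ exists by simultaneous induction. The induction is on the number of blow-ups needed to give strict normal crossings to $A\cup\bL$ or to $A\cup B\cup\bL$, respectively. If this number is zero, then $\bL$ is empty, or (in the first case) is a smooth branch transversal to $A$. Theorem \ref{node} applies in both situations. Otherwise, the total transform needs fewer blow-ups at each $y\in E$, so the assumptions hold by induction.
\end{proof}

\subsection{}
Let $\bL=\lambda L$, where $L$ is a single branch whose normalization has residue field $\BF_p$. Write $(L\cdot A,L\cdot B)=e(r,s)$ with $r,s$ coprime. In this subsection we ignore the monomials $\kappa$. Only one factor of \eqref{rule 2} is nontrivial, and there are three cases.
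\begin{itemize}
\item If $r>s$, the strict transform passes through $a$. The pair becomes $(r-s,s)$, and the rule applies $\sG$.
\item If $r<s$, it passes through $b$. The pair becomes $(r,s-r)$, and the rule applies conjugation by $\nabla$.
\item If $r=s=1$, it passes through some other point $y$, and $H=\nabla f_y\nabla^{-1}$.
\end{itemize}
This is the Euclidean algorithm. Let $g_{r,s}$ be the resulting automorphism of $\CH$. If we assign the matrices $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ to our two automorphisms, then the matrix of $g_{r,s}$ has first column $(r,s)$. We obtain
$$\CP_A(\lambda L)=g_{r,s}\big(\CP_{E'}(\lambda L')\big)\cdot1,$$
where $E'$ is the last exceptional curve and $L'$ is the strict transform, so that $L'\cdot E'=e$.

Now repeat this step, each time choosing the curve $B$ as in Newton's algorithm, until the branch is smooth and transversal to the exceptional curve. The pairs $(r_j,s_j)$ that occur are the Newton pairs of $L$.

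\begin{corollary}\label{knots}
If $L$ has Newton pairs $(r_1,s_1),\dots,(r_k,s_k)$ relative to $A$, then up to a monomial in $q$ and $p$,
$$\CP_A(\lambda L)=g_{r_1,s_1}\Big(g_{r_2,s_2}\big(\cdots g_{r_k,s_k}(P_\lambda)\cdot1\cdots\big)\cdot1\Big)\cdot1.$$
\end{corollary}

The value of the right hand side at $X=\bt^{-1}$, divided by $P_\lambda(\bt^{-1})$, is the definition in \cite{CD} of the DAHA--Jones polynomial of the iterated torus knot with these Newton pairs. Because we use $\tau_\pm^{-1}$, our $q$ and $t_\alpha$ are the inverses of theirs.

\subsection{}
As an example, take $\mathfrak{sl}_2$ with its fundamental weight $\lambda$. Let $L$ be the cusp $y^2=x^3$ and let $A$ be the line $x=0$. Then $\CP_A(\lambda L)=X^{-\alpha}+c+X^\alpha$, and $c$ can be computed directly from \eqref{def P}.

The curves with $C\cdot A=1$ have volume $p^{-1}$. A fraction $p^{-1}$ of them are tangent to the cusp and have $C\cdot L=3$. The rest have $C\cdot L=2$. Hence
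$$c=\frac{t-1}{p(1-q)}\Big((1-p^{-1})q^{-2}+p^{-1}q^{-3}-1\Big)=\frac{(t-1)(1+q+t^{-1})}{qt}.$$
At $X^\alpha=t^{-1}$ the polynomial equals $(1+t)(1+q^{-1}t^{-1}-q^{-1}t^{-2})$. The second factor is the refined Jones polynomial of the trefoil.

\section{The Three-Point Integral and Littlewood--Richardson Coefficients}\label{toda}

\subsection{}
Let $F$ be a non-archimedean local field of characteristic zero, with ring of integers $\CO_F$, uniformizer $\varpi$, valuation $v$ and residue field $\BF_p$. For a monic separable $f\in F[z]$, define $\delta(f)$ by
$$v(\operatorname{disc}f)=2\delta(f)+v\big(\operatorname{disc}(F[z]/f)\big),$$
where the second discriminant is that of the maximal order.

For a tuple $\mathbf f=(f_i)$ of pairwise coprime such polynomials, define $\omega(\mathbf f)$ by \eqref{weight}. The branches are now the irreducible factors of $f_i$, the numbers $d_b$ are the residue degrees of the corresponding fields, and $C_i\cdot C_j$ is replaced by $v(\operatorname{Res}(f_i,f_j))$. Let $d\mathbf f$ be Haar measure on the coefficients, with $\CO_F$ of volume $1$.

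Write $q=p^{-c}$. Where all the $f_i$ split over $F$, the measure $\omega(\mathbf f)\,d\mathbf f$ is a constant multiple of the Dotsenko--Fateev measure
$$\prod_{k<l}|z_k-z_l|^{c(\alpha_{i_k},\alpha_{i_l})}\prod_kdz_k,$$
in which $z_k$ is a root of $f_{i_k}$. For $\gamma=\sum n_i\alpha_i\in Q^+$, the \emph{three-point integral} is
$$I_\gamma(u,u')=\int_{\deg f_i=n_i}\omega(\mathbf f)\prod_iu_i^{v(f_i(0))}(u_i')^{v(f_i(1))}\,d\mathbf f.$$
We regard $u$ as a point of the torus with $u^{\alpha_i}=u_i$, and likewise $u'$.

\begin{theorem}\label{three point}
The integral converges absolutely if $|u_i|,|u_i'|<p<|u_iu_i'|$ for all $i$. It equals the rational function
\begin{equation}\label{three formula}
I_\gamma(u,u')=\bt^{-\gamma}\,[X^\gamma]\;P(X|u/\bt)\,P(X|u'/\bt)\,\Delta_+(X)\,\Phi\Big(X,\frac{q^{-\gamma}\bt}{uu'}\Big).
\end{equation}
If $\lambda$, $\mu$ and $\nu=\lambda+\mu-\gamma$ are dominant, this function is regular at $(q^{-\lambda},q^{-\mu})$, and the coefficient of $P_\nu$ in $P_\lambda P_\mu$ is
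$$\bt^\gamma\,I_\gamma(q^{-\lambda},q^{-\mu}).$$
\end{theorem}

\begin{proof}
Consider the regular surface $\BP^1_{\CO_F}$. Let $A$ be its special fiber, and let $B_0,B_1,B_\infty$ be the sections $z=0,1,\infty$. A monic polynomial $f$ of degree $n$ defines a horizontal divisor $C$ with $C\cdot A=n$. This is the same as a family of curves $C_y$ at the closed points of $A$.

Let $h=C\cdot B_\infty$, so that $\varpi^hf$ is primitive. By the homogeneity of resultants and discriminants,
\begin{gather*}
v(\operatorname{Res}(f,f'))=C\cdot C'-hn'-h'n,\qquad \delta(f)=\delta(C)-h(n-1),\\
v(f(0))=C\cdot B_0-h,\qquad v(f(1))=C\cdot B_1-h.
\end{gather*}
Here the invariants of $C$ are the sums of the local ones, with weights $d_y$.

The measure $p^{-h(n+1)}df$ is the standard measure on $\BP^n(F)$, which gives volume $p^{-nN}$ to each residue class modulo $\varpi^N$. By \eqref{ball}, the same is true of $\prod_ydC_y$. So $df=p^{h(n+1)}\prod_ydC_y$.

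Collect all the factors that depend on $h_i=C_i\cdot B_\infty$. They give $(u_i'')^{h_i}$, where
$$u_i''=\frac{p^{n_i+1}(pq_i^2)^{1-n_i}}{u_iu_i'}\prod_{j\neq i}q^{-(\alpha_i,\alpha_j)n_j}=\frac{t_i^2\,q^{-(\alpha_i,\gamma)}}{u_iu_i'}.$$
The integrand is now a product over the points of $A$. The points $0,1,\infty$ contribute $Z_{A,B}$ at $\bt S=u,u',u''$ respectively, and every other point contributes $Z_A$. By Theorem \ref{node} and \eqref{euler},
$$I_\gamma=\bt^{-\gamma}\,[X^\gamma]\;\Phi(X,u/\bt)\,\Phi(X,u'/\bt)\,\Phi(X,u''/\bt)\,\Delta_+(X)\,\Xi(X)^{-2}.$$
This is \eqref{three formula}.

To justify the computation, we must check that the coefficients of $Z_{A,B}$ over $\CO_F[[z]]$ converge absolutely when all $|(\bt S)^{\alpha_i}|<p$. The hypotheses say exactly that $u,u',u''$ lie in this domain. As in Lemma \ref{convergence}, it is enough to integrate $p^{\delta(f)}|f(0)|^s$, with $s>-1$, over the monic polynomials of degree $n$ in $\CO_F[z]$.

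There are finitely many \'etale algebras $K$ of degree $n$ over $F$. The Jacobian of the characteristic polynomial map on $K$ has absolute value a constant times $|\operatorname{disc}f|^{1/2}$. So on the polynomials with $F[z]/f\cong K$, the measure $p^{\delta(f)}df$ is the image of a Haar measure on the maximal order of $K$. The integral of $|N_{K/F}|^s$ over this order converges for $s>-1$.

Finally, at $(u,u')=(q^{-\lambda},q^{-\mu})$ the spectral parameters in \eqref{three formula} are $S_\lambda$, $S_\mu$ and $q^\nu\bt$. By Proposition \ref{series} the right hand side is regular there, with value
$$\bt^{-\gamma}\,[X^{-\nu}]\;P_\lambda P_\mu\,\Delta_+\,\Phi(X,q^\nu\bt).$$
Lemma \ref{dual} completes the proof.
\end{proof}

\end{document}
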